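\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}

\title{Removing the singular orbits of pseudo-Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

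\begin{abstract}
We determine when a smooth pseudo-Anosov flow on a closed orientable $3$-manifold, transitive or not, can be turned into an Anosov flow on the same manifold by changing it in an arbitrarily small neighborhood of its singular orbits. This is possible exactly when each singular orbit has $4k+2$ prongs, for some $k$, and rotates them trivially or by a half-turn.

This produces Anosov flows on fibered hyperbolic manifolds from entire strata of pseudo-Anosov maps. We deduce that in genus at least $3$ every integral symplectic matrix is the homological monodromy of a hyperbolic mapping torus with an Anosov flow, and that in every genus at least $2$ the monodromy can be taken in the Torelli group. These answer two questions of B\'eguin, Bonatti, Ma and Yu. In genus at least $5$, such monodromies are profinitely dense in the mapping class group.
\end{abstract}

\maketitle

\section{Introduction}

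A central problem about Anosov flows in dimension $3$ is to decide which manifolds carry them. Pseudo-Anosov flows are much easier to find: every fibered hyperbolic manifold has one. The two classes share a large part of their structure theory, developed without any transitivity assumption by Barthelm\'e, Bonatti and Mann \cite{BBM}, although the examples of \cite[Section 8]{BBM} show that singular orbits permit dynamics that no Anosov flow has.

It is natural to ask whether the singular orbits can be removed. The standard operations do not achieve this. Dehn surgery changes the manifold, and Mosher's dynamic blow-up \cite{Mosher} creates invariant annuli that destroy hyperbolicity. Here we show that singular orbits can nevertheless be removed, and we determine exactly when this can be done locally.

\subsection*{Statement of results}
A singular orbit has two local invariants: its number $p\geq3$ of stable prongs, and its \emph{rotation}, the cyclic permutation of these prongs by the first return map.

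\begin{theorem}[Resolution of singular orbits]\label{thm:main}
Let $\phi$ be a smooth pseudo-Anosov flow on a closed orientable $3$-manifold $M$. The following are equivalent.
\begin{enumerate}
\item Every singular orbit has $p\equiv2 \pmod 4$ prongs and rotation of order at most $2$.
\item For every neighborhood $V$ of the singular orbits, there is a smooth Anosov flow on $M$ that agrees with $\phi$ outside $V$.
\end{enumerate}
\end{theorem}

Smoothness is explained in Definition \ref{def:smooth}. Up to orbit equivalence it is automatic for transitive flows, hence on atoroidal manifolds (Remark \ref{rem:smooth}). In particular, a closed orientable hyperbolic manifold with a topological pseudo-Anosov flow satisfying (1) has an Anosov flow.

The construction replaces an orbit with $4k+2$ prongs by $4k+1$ regular orbits, placed at the vertices of a planar tree. The essential point is that $k$ of them run \emph{backwards}. For example, a $6$-pronged orbit becomes one reversed orbit surrounded by four with the original direction. Orbits passing between two oppositely directed orbits are sheared monotonically, and this keeps the stable and unstable directions apart.

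Circle-invariant blocks with such a shear come from the example of Bonatti and Langevin \cite{BL} and the fatgraph construction of Barbot and Fenley \cite{BF}, which is also the source of the singular examples in \cite{BBM}. In those works, as in \cite{BBY}, the resulting pieces are glued along closed transverse surfaces and the manifolds are toroidal. Our observation is that a fatgraph which is a tree with free legs can be substituted for a neighborhood of one orbit.

\smallskip
\noindent\textbf{Anosov flows on fibered hyperbolic manifolds.}
Let $S$ be a closed oriented surface of genus $g\geq2$, and write $M_f$ for the mapping torus of $f\in\Mod(S)$. B\'eguin, Bonatti, Ma and Yu \cite[Question 1.1]{BBMY} ask which hyperbolic $M_f$ carry Anosov flows. Theorem \ref{thm:main} gives a sufficient condition that can be read from the singularities of $f$.

\begin{corollary}\label{cor:strata}
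Let $f$ be a pseudo-Anosov map all of whose singularities have $2 \bmod 4$ prongs. Let $n_0$ be the odd part of the order of the permutation of the stable prongs by $f$. Then $M_{f^n}$ carries an Anosov flow for every positive multiple $n$ of $n_0$.
\end{corollary}

This applies to every pseudo-Anosov map in a stratum $\mathcal H(2k_1,\dots,2k_r)$ of abelian differentials or $\mathcal Q(4k_1,\dots,4k_r)$ of quadratic differentials.

The main theorem of \cite{BBMY} provides a finite index subgroup of $\Sp(2g,\bZ)$ each element of which is induced by some $f$ such that $M_f$ has an Anosov flow. The manifold is hyperbolic for generic elements of the subgroup. The authors ask whether the subgroup can be replaced by all of $\Sp(2g,\bZ)$, and whether $f$ can be a pseudo-Anosov element of the Torelli group \cite[Remark 1.6 and Question 1.12]{BBMY}. We answer the first question for $g\geq3$ and the second in every genus.

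Let $\cA\subset\Mod(S)$ be the set of \emph{pseudo-Anosov} classes $f$ such that $M_f$ carries an Anosov flow. For $m\geq1$, let $N_m$ be the normal closure of the $m$-th power of a Dehn twist about the boundary of a one-holed torus. It is a subgroup of the Torelli group.

\begin{theorem}[Prescribing the monodromy]\label{thm:monodromy}
Let $m\geq 1$.
\begin{enumerate}
\item If $g\geq2$, then $\cA$ meets $N_m$, and hence the Torelli group.
\item If $g\geq3$, then $\cA$ maps onto $\Sp(2g,\bZ)$.
\item If $g\geq5$, then $\cA$ meets every coset of $N_m$. In particular, $\cA$ maps onto every finite quotient of $\Mod(S)$.
\end{enumerate}
\end{theorem}

As in \cite{BBMY}, we change monodromies by surgery on periodic orbits that lie in fibers. A suspension has no such orbits, but its resolution does: an orbit can climb with the suspension and come back down next to a reversed orbit. This lets us twist in the forbidden direction about one of the curves in Penner's construction (Theorem \ref{thm:twist}). Modulo $N_m$, one such curve is enough to turn Penner's semigroup into a group.

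\subsection*{Outline}
Section \ref{sec:prelim} fixes the local model and recalls a criterion for hyperbolicity. The new flow is built in Section \ref{sec:trees} and shown to be Anosov in Section \ref{sec:hyp}. Section \ref{sec:obstruction} proves the converse, completing Theorem \ref{thm:main}. Section \ref{sec:fibers} finds periodic orbits in fibers, and Section \ref{sec:monodromy} proves Theorem \ref{thm:monodromy}. Examples are in Section \ref{sec:examples}.

\section{Preliminaries: local models and hyperbolicity}\label{sec:prelim}

Throughout, $M$ is closed and orientable. Our reference for topological pseudo-Anosov flows is \cite{BM}. The \emph{normal bundle} of a nonsingular vector field $X$ is $\nu=TM/\R X$. The derivative of the flow acts on $\nu$, and its action along an orbit segment is unaffected by time changes.

\subsection{The local model}
For $p\geq2$, let $\Pi_p$ be the plane obtained by gluing $2p$ copies of the quadrant $\{x,y\geq0\}$ in a cycle, alternately along their $x$-axes and their $y$-axes. Set
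\[
Y=x\partial_x-y\partial_y,\qquad H=\pm xy,
\]
where the sign alternates from one quadrant to the next. Both are smooth away from the origin, and $dH(Y)=0$. Let $\rho$ be the rotation that shifts the quadrants by some even number, and let $\tau>0$. The model for a singular orbit is the field $Y+\partial_\theta$ on
\[
(\Pi_p\times\R)\,/\,(z,\theta+\tau)\sim(\rho z,\theta).
\]

\begin{definition}\label{def:smooth}
A pseudo-Anosov flow $\phi$ is \emph{smooth} if it is generated by a smooth vector field on the complement $M^\circ$ of its singular orbits, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item A neighborhood of each singular orbit is orbit equivalent to a neighborhood of the singular orbit of a model, by a map that is a diffeomorphism off that orbit.
\item The weak foliations define a continuous invariant splitting $\nu=E^s\oplus E^u$ over $M^\circ$. For some continuous norm on $\nu$ and constants $C\geq1$, $\kappa>0$, we have
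\[
\|D\phi^t|_{E^s}\|\leq Ce^{-\kappa t}\quad\text{and}\quad\|D\phi^{-t}|_{E^u}\|\leq Ce^{-\kappa t}\qquad(t\geq0).
\]
\end{enumerate}
\end{definition}

\begin{rem}\label{rem:smooth}
Suspensions of pseudo-Anosov maps satisfy this definition, as do the smooth pseudo-Anosov flows of \cite[Section 5]{AT}. Every transitive topological pseudo-Anosov flow is orbit equivalent to a smooth one, by \cite{Shannon} and \cite[Theorem 5.11]{AT}. On an atoroidal manifold transitivity is automatic \cite[Corollary 1.4]{BBM}.
\end{rem}

The model is invariant under homotheties of $\Pi_p$, so we may assume that the charts in (i) are disjoint and contain $\{x,y\leq2\}$. For $0<\delta<1$, consider the polygon
\[
P_\delta=\{x\leq1,\ y\leq1,\ xy\leq\delta\}\subset\Pi_p .
\]
It has $p$ \emph{entry sides} $\{y=1\}$, $p$ \emph{exit sides} $\{x=1\}$ and $2p$ \emph{tangent sides} $\{xy=\delta\}$. The function $c=H$ identifies each entry or exit side with $[-\delta,\delta]$. The image $\cB_\delta$ of $P_\delta\times\R$ in $M$ is a solid torus, which we call the \emph{block} of the singular orbit. Its entry and exit annuli have coordinates $(c,\theta)$, in which the passage of $\phi$ through the block is
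\begin{equation}\label{eq:old}
(c,\theta)\longmapsto(c,\theta-\log|c|),\qquad c\neq0.
\end{equation}

\subsection{The orbit space}
We use the following facts about a pseudo-Anosov flow and the action of $\pi_1(M)$ on its orbit space, which is a plane.
\begin{enumerate}[label=(O\arabic*)]
\item\label{O1} Periodic orbits have infinite order in $\pi_1(M)$. A nontrivial element fixes at most one point on each leaf of the orbit space.
\item\label{O2} Two points fixed by the same nontrivial element are joined by a finite chain of lozenges. Each quadrant of a point contains at most one lozenge with a corner at that point.
\item\label{O3} The stable leaves of nonsingular periodic orbits are dense, and so are their unstable leaves.
\end{enumerate}
For the first two see \cite{BM} or \cite[Section 2]{BBM}. The third holds without transitivity by \cite[Lemma 6.2 and Proposition 6.3]{BBM}.

\subsection{A criterion for hyperbolicity}
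The next lemma is a form of the quasi-Anosov criterion of Sacker--Sell and Ma\~n\'e \cite{SS,Mane}. We include the short proof.

\begin{lemma}\label{lem:criterion}
Let $\psi$ be a smooth nonsingular flow on $M$ and $\Psi^t$ its action on $\nu$. Suppose that no nonzero vector has a bounded $\Psi$-orbit, and that each fiber of $\nu$ contains a forward unbounded vector and a backward unbounded vector. Then $\psi$ is Anosov.
\end{lemma}

\begin{proof}
There is a constant $K$ such that
\begin{equation}\label{eq:max}
|\Psi^t\xi|\leq K\max(|\xi|,|\Psi^T\xi|)\qquad\text{for all }\xi\in\nu\text{ and }0\leq t\leq T.
\end{equation}
Otherwise, take segments of $\Psi$-orbits violating this with $K\to\infty$, and rescale each so that its longest vector has norm $1$. A limit of these longest vectors has a bounded orbit.

Let $\nu^s$ be the set of forward bounded vectors. If $\xi\in\nu^s$, every limit of $\Psi^t\xi$ as $t\to\infty$ has a bounded orbit, so $\Psi^t\xi\to0$. By \eqref{eq:max}, $|\Psi^t\xi|\leq K|\xi|$ for $t\geq0$, and so $\nu^s$ is closed. If there were unit vectors $\xi_n\in\nu^s$ and times $T_n\to\infty$ with $|\Psi^{T_n}\xi_n|\geq1/2$, a limit of the $\Psi^{T_n}\xi_n$ would have a bounded orbit. Hence $\nu^s$ is uniformly exponentially contracted. The same holds in negative time for the set $\nu^u$ of backward bounded vectors.

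Fix $q\in M$, and let $\mu(t)$ be the minimum of $|\Psi^t\xi|$ over unit vectors at $q$. If $\mu(t)\to\infty$, then \eqref{eq:max} shows that every vector over an $\omega$-limit point of $q$ is backward bounded, contrary to assumption. So $\mu$ is bounded along a sequence $t_n\to\infty$, and by \eqref{eq:max} a limit of minimizing vectors lies in $\nu^s_q$. Thus $\nu^s_q\neq0$, and likewise $\nu^u_q\neq0$. These subspaces meet trivially, so $\nu=\nu^s\oplus\nu^u$ is a hyperbolic splitting. For a nonsingular flow on a closed manifold, this is equivalent to the Anosov property \cite[Proposition 1.1]{Doering}.
\end{proof}

\section{Trees of periodic orbits}\label{sec:trees}

In this section we construct the new flow. We first split the singularity of $Y$ into saddles, and then choose the motion in the $\theta$ direction.

\begin{definition}[Resolving tree]
A \emph{resolving tree} is a finite planar tree $\Gamma$, together with disjoint rays called \emph{legs} going from its vertices to infinity, and a sign $\varepsilon(v)=\pm1$ for each vertex, such that:
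\begin{enumerate}[label=(\roman*)]
\item every vertex has valence $4$, counting legs;
\item the two ends of an edge have opposite signs;
\item every leg starts at a positive vertex.
\end{enumerate}
Its \emph{faces} are the complementary regions of the edges and legs.
\end{definition}

If there are $k$ negative vertices, there are $4k$ edges, $3k+1$ positive vertices and $8k+4$ legs. Every $k\geq1$ occurs. Take a straight path with $2k+1$ vertices and signs $+,-,\dots,-,+$. Attach a new positive vertex on each side of each negative one. Add a leg on each side of each interior positive vertex of the path, and three legs at each extremal vertex of the tree. This example is symmetric under the half-turn about the middle vertex of the path.

Let $p=4k+2$ and $\rho^2=\mathrm{id}$. Choose a resolving tree with $2p$ legs, taking the symmetric one if $\rho\neq\mathrm{id}$. Match its legs with the quadrants of $\Pi_p$ in any way that respects the cyclic order. The faces then correspond to the entry and exit sides of $P_\delta$, and we call them entry and exit faces.

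\begin{lemma}[Splitting the singularity]\label{lem:planar}
For every $\delta\in(0,1)$, one can replace a disc about the origin in $\{x,y<\sqrt\delta\}$ by a smooth disc, and extend $\rho$, $H$ and $Y$ smoothly over it, so that:
\begin{enumerate}[label=(\roman*)]
\item $H$ and $Y$ are $\rho$-invariant, and $dH(Y)=0$.
\item The zeros of $Y$ correspond to the vertices of $\Gamma$. Near the zero $v$ there are coordinates in which $Y=x\partial_x-y\partial_y$ and $H=c_v+xy$.
\item Every separatrix joins its saddle to an entry or exit side. The separatrices cut $P_\delta$ into \emph{strips}, one for each edge or leg $e$. The strip of $e$ consists of orbit segments going from the entry side to the exit side of the two faces adjacent to $e$.
\item The function $H$ parametrizes these segments by the open interval between $c_v$ and $c_{v'}$ if $e$ is an edge $vv'$, and by $(c_v,\delta]$ or $[-\delta,c_v)$ if $e$ is a leg at $v$. As $H\to c_v$, they converge to the union of two separatrices of $v$.
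\end{enumerate}
\end{lemma}

\begin{proof}
Each edge separates the legs into two sets of odd size, so it lies between an entry face and an exit face. Orient every edge and leg so that its entry face is on the left. Changing the sign of $H$ if needed, the outgoing legs correspond to the quadrants where $H>0$. Orientations alternate around each vertex, and are coherent along the boundary of each face. As $\Gamma$ is a tree, for small $\eta>0$ there are numbers $c_v\in(-\frac14,\frac14)$ that increase by $2\eta$ along each oriented edge.

For each vertex $v$, take a copy of $(\Pi_2,Y)$. Match its quadrants with the edges and legs at $v$, so that its stable half-axes correspond to entry faces. Define $H=c_v+xy$ in the quadrants of outgoing edges and legs, and $H=c_v-xy$ in the others. Keep the octagon given in the quadrant of $e$ by
\[
x\leq1,\qquad y\leq1,\qquad xy\leq\eta_e .
\]
Here $\eta_e=\eta$ for an edge, and for a leg $\eta_e$ is chosen so that $H=\pm\frac14$ on the side $xy=\eta_e$. Near that side, $H$ and $\sigma=\log y/\log(xy)\in[0,1]$ are coordinates. For each edge of $\Gamma$, use these coordinates to glue the two corresponding sides.

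The result is a disc $P$ with a smooth function $H$ whose level curves are oriented. It has a tangent side for each leg. It has an entry or exit side for each face, and $H$ identifies this side with $[-\frac14,\frac14]$ because the boundary of the face is coherently oriented. Thus a collar of $\partial P$ is diffeomorphic to a collar of $\partial P_{1/4}$, by a map preserving $H$ and the orientation of its level curves. Use this map to substitute $P$ for $P_{1/4}$.

Extend $Y$ over $P$ by a smooth field directing the level curves, equal to the linear field near each saddle and to the original field near $\partial P$. If $\rho\neq\mathrm{id}$, the half-turn of $\Gamma$ fixes a vertex and preserves the orientations of edges, hence the numbers $c_v$, and all choices can be made equivariantly. Properties (i)--(iv) can be read off from the octagons. Finally, shrink the modification by the homothety of ratio $\sqrt\delta/2$, rescaling $H$ accordingly.
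\end{proof}

We keep the notation $P_\delta$ for the modified polygon. Given a function $w$ on $P_\delta$ and a strip, let $h(c)=\int w\,dt$ be the integral of $w$ along the segment of $Y$-orbit at level $c$ in that strip. The signs in the tree are used in the following lemma.

\begin{lemma}[Monotone shear]\label{lem:shear}
There is a smooth $\rho$-invariant function $w$, equal to $1$ near $\partial P_\delta$ and to $\varepsilon(v)$ near each saddle $v$, such that $|h'|\geq1/(2\delta)$ on every strip. On the strip of an edge, $h$ is onto $\R$.
\end{lemma}

\begin{proof}
Start with any invariant $w_0$ having the prescribed values, and let $h_0$ be its integral in a given strip. The time spent in a fixed box around $v$ is $-\log|c-c_v|$ plus a constant. So near the end $c_v$ of the interval,
\[
h_0(c)=-\varepsilon(v)\log|c-c_v|+(\text{a function smooth at }c_v).
\]
For an edge, the two signs are opposite. Hence $h_0$ tends to $+\infty$ at one end and to $-\infty$ at the other, and $h_0'$ tends to infinity at both ends with the sign appropriate to a monotone function with these limits.

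For a leg with interval $(c_v,\delta]$, we have $\varepsilon(v)=1$. Hence $h_0\to+\infty$ and $h_0'\to-\infty$ at $c_v$, while $h_0'=-1/c\leq-1/\delta$ near $\delta$ by \eqref{eq:old}. The case $[-\delta,c_v)$ is symmetric.

In each case there is therefore a smooth function $h$ with $|h'|\geq1/(2\delta)$ that agrees with $h_0$ sufficiently near the two ends. Add to $w_0$ a function, compactly supported in the interior of the strip, whose integral at level $c$ is $h(c)-h_0(c)$. A nontrivial $\rho$ permutes the strips freely, so this can be done equivariantly.
\end{proof}

The field
\[
X=Y+w\,\partial_\theta
\]
is smooth and nonsingular on the mapping torus of $\rho\colon P_\delta\to P_\delta$. It has a hyperbolic periodic orbit over each $\rho$-orbit of saddles, and its passage over a strip is
\begin{equation}\label{eq:new}
(c,\theta)\longmapsto(c,\theta+h(c)).
\end{equation}
The new block is a solid torus with the same boundary collar and the same meridian as $\cB_\delta$, so we may identify the two. If $\phi$ satisfies (1) of Theorem \ref{thm:main}, we make this replacement at every singular orbit. After a time change we obtain a smooth flow $\psi$ on $M$, equal to $\phi$ outside the blocks. We call it a \emph{resolution} of $\phi$.

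\section{Hyperbolicity of the resolved flow}\label{sec:hyp}

The charts, and hence the blocks, can be chosen inside any neighborhood of the singular orbits. So the implication (1)$\Rightarrow$(2) of Theorem \ref{thm:main} follows from the next proposition. The symbols $E^s$, $E^u$ and $C$ always refer to $\phi$.

\begin{proposition}\label{prop:anosov}
For small $\delta$, the resolution $\psi$ is Anosov. Its unstable line field in $\nu$ is transverse to $E^s$ outside the blocks, and is transverse to the level sets of $H$ along every orbit segment that crosses a block.
\end{proposition}

Write $\xi=\xi^s+\xi^u$ for the decomposition of a normal vector outside the interiors of the blocks.

\begin{lemma}\label{lem:cone}
For small $\delta$, every nonzero vector $\xi$ on an entry annulus with $|\xi^s|\leq C|\xi^u|$ satisfies $dH(\xi)\neq0$ and is forward unbounded under $\psi$. Similarly, every nonzero vector on an exit annulus with $|\xi^u|\leq C|\xi^s|$ is backward unbounded.
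\end{lemma}

\begin{proof}
We prove the first assertion; the second follows by reversing time. Identify $\nu$ along the entry and exit annuli with their tangent planes. On the circle $c=0$, the vector $\partial_\theta$ spans $E^s$ in an entry annulus and $E^u$ in an exit annulus. By continuity and compactness, there is $\kappa_0>0$ such that, for all small $\delta$, the vectors in the statement satisfy $|dc(\xi)|\geq\kappa_0|\xi|$.

Suppose the orbit crosses the block. By \eqref{eq:new}, the image of $\xi$ on the exit annulus is
\[
\xi_1=h'(c)\,dc(\xi)\,\partial_\theta+O(|\xi|),
\]
with an implied constant independent of $\delta$. By Lemma \ref{lem:shear}, as $\delta\to0$ the ratio $|\xi_1|/|\xi|$ tends uniformly to infinity, and the direction of $\xi_1$ tends uniformly to $E^u$. Fix $\delta$ so small that
\[
|\xi_1^u|\geq2C|\xi^u|\qquad\text{and}\qquad|\xi_1^s|\leq C^{-1}|\xi_1^u|.
\]
The orbit now follows $\phi$. If it reaches an entry annulus again, the image $\xi_2$ there satisfies
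\[
|\xi_2^u|\geq C^{-1}|\xi_1^u|\geq2|\xi^u|,\qquad|\xi_2^s|\leq C|\xi_1^s|\leq|\xi_1^u|\leq C|\xi_2^u|.
\]
So the argument can be repeated, and $\xi$ is unbounded if the orbit crosses blocks infinitely often.

There are two other possibilities. The orbit may leave the blocks for the last time. It then follows $\phi$ in a compact subset of $M^\circ$, and the nonzero unstable component of the vector grows exponentially. Or it may enter a block and never leave. It then lies over a stable separatrix, so $\|dH\|\to0$ along it. Since $H$ is a first integral, $dH$ has a constant nonzero value on the images of the vector, which are therefore unbounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:anosov}]
We check the hypotheses of Lemma \ref{lem:criterion}. They hold along the periodic orbits over the saddles. As $Y$ has no saddle connections, every other orbit contains a maximal segment $O$ outside the blocks. We include in $O$ its endpoints, if it has any.

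Let $\xi\neq0$ be a backward bounded vector on $O$. If $O$ has no initial point, then $\xi^s=0$. If it has one, then $|\xi^s|<C^{-1}|\xi^u|$ there, by Lemma \ref{lem:cone}. In both cases
\begin{equation}\label{eq:cone}
|\xi^s|<C|\xi^u|\quad\text{all along }O.
\end{equation}
Every nonzero vector satisfying \eqref{eq:cone} is forward unbounded: by Lemma \ref{lem:cone} if $O$ has a terminal point, and by the expansion of $E^u$ otherwise. So no nonzero vector has a bounded orbit, and nonzero vectors of $E^u$ are forward unbounded. By symmetry, those of $E^s$ are backward unbounded. Hence $\psi$ is Anosov.

Its unstable vectors satisfy \eqref{eq:cone}, so they are transverse to $E^s$. By Lemma \ref{lem:cone} they satisfy $dH\neq0$ at each entry point, and therefore throughout the crossing.
\end{proof}

\section{The two obstructions}\label{sec:obstruction}

We now prove (2)$\Rightarrow$(1) in Theorem \ref{thm:main}. Fix a singular orbit $\gamma$ of $\phi$, with $p$ prongs and rotation $\rho$. The first obstruction comes from $\pi_1(\mathrm{SO}(3))=\bZ/2$, and the second from the orbit space.

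\begin{proposition}
If condition (2) of Theorem \ref{thm:main} holds, then $p\equiv2\pmod4$.
\end{proposition}

\begin{proof}
By \ref{O3}, there is a small disc $\Delta$ transverse to $\phi$ and meeting $\gamma$ once, whose boundary consists of $2p$ arcs lying alternately in stable and unstable leaves of nonsingular periodic orbits. The closure of the forward orbits of the stable arcs and the backward orbits of the unstable arcs is disjoint from the singular orbits. Let $\psi$ be an Anosov flow that agrees with $\phi$ near this closure, and let $\nu^s\oplus\nu^u$ be its splitting.

Along a stable arc, $E^s$ is forward bounded under $\psi$, so $E^s=\nu^s$. Likewise $E^u=\nu^u$ along an unstable arc. Thus $\nu^u$ is transverse to $E^s$ on all of $\partial\Delta$, and is homotopic to $E^u$ there. Viewed as a line field tangent to $\Delta$ along its boundary, it therefore has winding number $1-p/2$.

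Over the disc $\Delta$, the flow direction and the strong bundles of $\psi$ can be oriented, and give a frame of $TM$. So $1-p/2$ is an integer. Along $\partial\Delta$ the flow direction is positively transverse to $\Delta$, so the loop of frames is homotopic to $1-p/2$ full turns about a fixed axis. This loop extends over $\Delta$, and hence $1-p/2$ is even.
\end{proof}

\begin{proposition}
If condition (2) of Theorem \ref{thm:main} holds, then $\rho^2=\mathrm{id}$.
\end{proposition}

\begin{proof}
Fix a block $\cB$ of $\gamma$, and an Anosov flow $\psi$ that agrees with $\phi$ near $\partial\cB$. Let $\wt\cB\cong P_\delta\times\R$ be a lift to the universal cover, and let $g$ generate its stabilizer. The exit set of $\wt\cB$ has $p$ components, which $g$ permutes as $\rho^{\pm1}$. All orbits and leaves below are those of $\psi$.

Among points of $\wt\cB$, leaving through a given exit component is an open condition. The two boundary lines of an entry component leave through different exit components. So some orbit stays in $\cB$ for all positive time. The maximal invariant set of $\cB$ lies in its interior, and the closing lemma gives a periodic orbit $\alpha\subset\cB$. A lift $\wt\alpha\subset\wt\cB$ is invariant under a nontrivial power of $g$. Let $W$ be one of its unstable half-leaves.

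We claim that every orbit in $W$ leaves $\wt\cB$. Suppose that $o\subset W$ does not. Apply the closing lemma to a recurrent point in the $\omega$-limit set of its projection. We obtain times $t_n\to\infty$ and lifts $\wt\beta_n\subset\wt\cB$ of a periodic orbit in $\cB$, with $\wt\beta_n$ passing as close to $o(t_n)$ as we like. The stable leaf of $\wt\beta_n$ then meets the unstable leaf of $\wt\alpha$. A nontrivial power of $g$ fixes both orbits, hence also this intersection, and \ref{O1} gives $\wt\beta_n=\wt\alpha$. In the universal cover a leaf meets a foliation chart in at most one plaque. So $o(t_n)$ lies in the local unstable leaf of $\wt\alpha$ for all $n$. This is impossible for an orbit in $W$, and the claim follows.

Since $W$ is connected, all its orbits first leave $\wt\cB$ through the same exit component. It is now enough to show that $g^2W=W$, for then $\rho^2$ fixes an exit side.

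The element $g$ acts on the orbit space of $\psi$ preserving orientation, and has a periodic point $\wt\alpha$. By Brouwer's theorem it has a fixed point $z$. As $z$ is nonsingular, $g^2$ preserves its four quadrants. By \ref{O2}, a chain of lozenges joins $z$ to $\wt\alpha$. If $g^2$ preserves the quadrants at one corner of a lozenge, then it preserves the lozenge, its other corner, and all quadrants at that corner. By induction $g^2$ fixes $\wt\alpha$ and its half-leaves.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:strata}]
The order of the permutation of the stable prongs by $f^n$ is a power of $2$. So the rotation of a singular orbit of its suspension has order a power of $2$. This order divides $p\equiv2\pmod4$, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Periodic orbits in fibers}\label{sec:fibers}

We now apply the resolution to the maps given by Penner's construction \cite{Penner}. Write $T_a$ for the Dehn twist about a curve $a$.

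\begin{definition}
A \emph{Penner system} on $S$ is a transverse pair of oriented multicurves $A=\bigcup a_i$ and $B=\bigcup b_j$ that cuts $S$ into discs, with all intersections of the same sign. It is \emph{resolvable} if each disc has $8k+4$ sides for some $k\geq1$. An \emph{end curve} is a component of $B$ that meets $A$ in exactly one point.
\end{definition}

\begin{theorem}[Twisting in both directions]\label{thm:twist}
Let $(A,B)$ be a resolvable Penner system with an end curve $b$. Let $f$ be a product of the twists $T_{a_i}$, $T_{b_j}^{-1}$ and $T_b$ in which every curve of the system occurs. Then $M_f$ carries an Anosov flow.
\end{theorem}

Let $a$ be the component of $A$ that meets $b$. Delete the letters $T_b$ from $f$, and add a letter $T_b^{-1}$ if there is none. This gives a word $F=g_1\cdots g_\ell$ in the $T_{a_i}$ and $T_{b_j}^{-1}$ that uses all of them. Extend the sequence $(g_n)$ periodically, and set
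\[
\cN=\{n\in\bZ: g_n=T_a\}.
\]
Since $T_b$ commutes with every letter except $T_a$, a conjugate of $f$ is obtained from $F$ by inserting a power of $T_b$ after each letter $T_a$. We will realize these insertions by surgery on periodic orbits of a resolved flow on $M_F$.

\subsection{The flat structure}
We describe $F$ by moves on quadrangulations, of the kind studied in \cite{DU}. Assign to each $a_i$ a vector $\mathbf u_i$ in the open first quadrant of $\R^2$, and to each $b_j$ a vector $\mathbf v_j$ in the open second quadrant. In the quadrangulation of $S$ dual to $A\cup B$, make the cell of a point of $a_i\cap b_j$ a parallelogram, with sides $\mathbf u_i$ crossing $a_i$ and sides $\mathbf v_j$ crossing $b_j$. This makes $S$ a translation surface. Each corner of a parallelogram contains exactly one horizontal or vertical ray, so a disc with $2p$ sides gives a $p$-pronged singularity.

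The parallelograms along $a_i$ form an annulus. Its universal cover is the planar band between a broken line with edges $\mathbf v_j$ and the translate of this line by $\mathbf u_i$. The deck translation $\mathbf h_i$ is the sum of the $\mathbf v_j$ over the crossings on $a_i$. Both broken lines have negative slope. Consequently, if $\mathbf u_i+\mathbf h_i$ is still in the open first quadrant, we can cut the annulus into parallelograms again, using segments with this vector. The new quadrangulation is the image of the old one by a Dehn twist about $a_i$. The same move along $b_j$ gives a twist of the opposite handedness. Reversing the orientation of $A$ if necessary, these twists are $T_{a_i}$ and $T_{b_j}^{-1}$. A move does not change the ray in any corner, since each parallelogram keeps its two sides on the boundary of the annulus.

Each move multiplies the list of vertical components of the $\mathbf u_i,\mathbf v_j$ by a nonnegative matrix. It multiplies the list of absolute horizontal components by the inverse matrix. Every curve occurs in $F$ and $A\cup B$ is connected, so the product of these nonnegative matrices, in either order, is irreducible. By the Perron--Frobenius theorem, we can choose the initial vectors so that all the moves $g_1,\dots,g_\ell$ are allowed, and together they multiply vertical components by some $\lambda>1$ and horizontal components by a constant. That constant is $\lambda^{-1}$, as the area is unchanged.

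Thus $F$ is represented by an affine map with derivative $\mathrm{diag}(\lambda^{-1},\lambda)$, which fixes every singularity and every prong. We have quadrangulations $Q_n$, $n\in\bZ$, with $Q_n$ isotopic to $g_1\cdots g_n(Q_0)$ for $n\geq0$, and $Q_{n+\ell}=F(Q_n)$. Let $\beta_n$ be the curve that corresponds to $b$ in $Q_n$.

\begin{lemma}\label{lem:L}
There are a singularity $s$, a horizontal ray $R^u$ and a vertical ray $R^s$ at $s$, with three quadrants between them, that have the following property. For $n\in\cN$, the curve $\beta_n$ is isotopic to a simple closed curve $I_n\cup J_n$, where $I_n\subset R^u$ and $J_n\subset R^s$ are segments from $s$ to a point $z_n$. If $m<n$, then $I_n\subsetneq I_m$ and $J_m\subsetneq J_n$.
\end{lemma}

\begin{proof}
Develop the parallelogram of $a\cap b$ in $Q_n$, with vertices $0,\mathbf u,\mathbf v,\mathbf u+\mathbf v$. As $b$ is an end curve, its two sides parallel to $\mathbf v$ are identified. So $[0,\mathbf u]$ is a loop at a singularity $s$, homotopic to $\beta_n$. Let $I_n$ go from $0$ to $z_n=(u_1,0)$, and let $J_n$ go from $\mathbf u=(u_1,u_2)$ to $z_n$.

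Turning counterclockwise at $s$ from $I_n$, we meet the upward ray in the corner $0$, the leftward ray in the corner $\mathbf u$, and then $J_n$. So $I_n$ and $J_n$ lie on rays three quadrants apart, and these rays do not depend on $n$.

Apart from its endpoints, the path $I_n\cup J_n$ lies in the open band covering the annulus of $a$, because the boundary lines of the band have negative slope. The deck translation moves it strictly up and to the left, so it is disjoint from all its translates. It therefore projects to a simple closed curve homotopic, and hence isotopic, to $\beta_n$. Finally, each move $T_a$ decreases $u_1$ and increases $u_2$, and the other moves leave $\mathbf u$ unchanged.
\end{proof}

\subsection{Closing up the orbits}
Write $M_F$ as the quotient of $S\times\R$ by $(z,\theta)\mapsto(Fz,\theta+\tau)$, where $\tau=\log\lambda$. Let $\phi$ be the flow along the second factor. We work equivariantly in $S\times\R$, and call $\theta$ the \emph{height}. Model coordinates $x,y$ at a singular orbit are the flat coordinates multiplied by $e^\theta/r$ and $e^{-\theta}/r$. Here $r>0$ is a small constant, chosen so that $r^2<|I_n||J_n|$ for all $n\in\cN$.

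Resolve $\phi$, placing the tree at $s$ so that the three quadrants between $R^u$ and $R^s$ are the legs of an extremal vertex. The strip of the edge at this vertex goes from the entry side on $R^s$ to the exit side on $R^u$. In what follows, $h$ and the entry and exit annuli are those of this strip.

The $\phi$-orbit over the point of $R^u$ at distance $t$ from $s$ crosses the exit annulus at height $\log(r/t)$. The orbit over the point of $R^s$ at distance $t$ crosses the entry annulus at height $\log(t/r)$. So the orbit over $z_n$ crosses first the one and then the other. In between, it is disjoint from the local prongs $\{xy=0,\ x,y\leq1\}$, to which the blocks shrink as $\delta\to0$.

For a point near $z_n$, let $(c,\theta)$ and $(c',\theta')$ be the coordinates at which its $\phi$-orbit crosses $\{x=1\}$ and $\{y=1\}$. As $R^u$ and $R^s$ are transverse, $(c,c')$ is a coordinate system near $z_n$. For small $\delta$, the segments with $|c|,|c'|\leq\delta$ meet the blocks only at their ends. Along the line $c=c'$, the function $\theta-\theta'$ is continuous and bounded. By Lemma \ref{lem:shear} and the intermediate value theorem, there is a point with
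\[
c=c'=c_n,\qquad\theta=\theta'+h(c_n).
\]
This gives a periodic orbit $\alpha_n$ of the resolution $\psi$, lifted to $S\times\R$. It consists of a segment $O_n$ of $\phi$-orbit rising from a height $\theta_n$ to a height $\theta_n'$, followed by one \emph{passage} through the block. It is homotopic to $I_n\cup J_n$. We choose the $\alpha_n$ equivariantly. As $\delta\to0$,
\[
\theta_n\to\log(r/|I_n|),\qquad\theta_n'\to\log(|J_n|/r),
\]
so both heights increase strictly with $n\in\cN$ when $\delta$ is small.

\begin{proposition}\label{prop:level}
For small $\delta$, the link $\bigcup_{n\in\cN}\alpha_n$ is equivariantly isotopic to the link $\bigcup_{n\in\cN}\beta_n\times\{n\tau/\ell\}$. The unstable leaf of each $\alpha_n$ is orientable, and the isotopy takes its framing to the framing given by the fiber.
\end{proposition}

\begin{proof}
\textbf{Step 1: straightening the passages.}
Parametrize each passage by the time $t$ of the planar field $Y$. Interpolate linearly between its height function and the affine function of $t$ with the same end values. Passages at different levels of $H$ lie over disjoint arcs, and passages at the same level are $\theta$-translates of each other. So this is an isotopy of the link, which preserves $H$. We keep the notation $\alpha_n$. Now $\theta-t$ is strictly decreasing along each passage.

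Let $Z$ be the vector field equal to $Y+\partial_\theta$ in the resolved blocks and to the generator of $\phi$ elsewhere. It satisfies $d\theta(Z)=1$, and differs from the generator of $\phi$ only where $x,y<\sqrt\delta$.

\begin{claim}
For small $\delta$, if a $Z$-orbit meets $\alpha_m$ at $q$ and later meets $\alpha_n$ at $q'$, then either $m<n$, or $m=n$ and $q,q'\in O_n$.
\end{claim}

\begin{proof}
Suppose $m\geq n$. If $q\in O_m$, move it back to the initial point of $O_m$. If $q'\in O_n$, move it forward to the terminal point of $O_n$. Now both points are on passages.

During one crossing of the block, a $Z$-orbit keeps $H$ and $\theta-t$ constant. It therefore meets each passage at most once. The passages that it meets are $\theta$-translates of each other, and it meets them in order of increasing height, that is, of increasing index. So the segment from $q$ to $q'$ must leave the block.

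Consider its subsegment from the first exit to the last entry. This starts with $c=c_m$ at height at least $\theta_m$, and ends with $c'=c_n$ at height at most $\theta_n'$. Since $m\geq n$, its length is bounded independently of $\delta$, and up to the deck group there are finitely many possibilities for $(m,n)$. It starts at a definite distance from the singular orbits, so for small $\delta$ it is a segment of $\phi$-orbit.

Any limit of such subsegments as $\delta\to0$ lies over a point of $I_m\cap J_n$ other than $s$. But $I_m\subset I_n$ and $I_n\cap J_n=\{s,z_n\}$. So that point is $z_n$, and $m=n$. Hence, for small $\delta$, we have $m=n$ and the subsegment lies over the coordinate patch at $z_n$. It has $c=c'=c_n$, so it is $O_n$, and $q,q'$ are its endpoints.
\end{proof}

\noindent\textbf{Step 2: pushing into fibers.}
By the claim, the projection of $\alpha_n$ to a fiber along $Z$ collapses $O_n$ and makes no other identification. Its image is a simple closed curve, isotopic to $\beta_n$. Let $\Sigma_n$ be the annulus formed by the $Z$-orbits through $\alpha_n$.

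For $0\leq u<1$, slide the point of $\alpha_n$ at height $\theta$ along its $Z$-orbit to the height $(1-u)\theta+un\tau/\ell$. By the claim, this preserves the order of the points of the link on every $Z$-orbit, so it is an equivariant isotopy. For $u$ near $1$, the components lie in disjoint thin neighborhoods of the fibers at heights $n\tau/\ell$. Each is an essential simple curve in $\Sigma_n$, and we finish by an isotopy within that annulus.

\smallskip
\noindent\textbf{Step 3: the framing.}
The derivative of $F$ has positive eigenvalues, so $E^s$ is co-orientable in $\nu$. By Proposition \ref{prop:anosov}, the unstable line field of $\psi$ is orientable outside the blocks. Every loop can be pushed off the blocks, so it is orientable everywhere.

Let $\xi$ be a nonzero unstable field along the original orbit $\alpha_n$. By Proposition \ref{prop:anosov} we may assume $dH(\xi)>0$ along the passage, and this persists through Step 1. Along the passage, $\Sigma_n$ is contained in a level set of $H$, so $\xi$ points to one side of this two-sided annulus. Along $O_n$, the annulus has a corner with faces $\{c=c_n\}$ and $\{c'=c_n\}$. The direction of $\xi$ is flow invariant, so both $dc(\xi)>0$ and $dc'(\xi)>0$ hold all along $O_n$. Thus $\xi$ points to the chosen side of both faces, and hence of the corner.

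It follows that a small push-off of $\alpha_n$ along $\xi$ is disjoint from $\Sigma_n$. After Step 2, this is the framing given by the fiber.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twist}]
Let $\alpha$ be a periodic orbit of an Anosov flow, with orientable leaves, and let $k$ be any integer. By Goodman \cite{Goodman}, the manifold obtained by $1/k$ surgery on $\alpha$, relative to the framing of its leaves, carries an Anosov flow. The modification takes place in a small neighborhood of $\alpha$, so it can be performed on several orbits in turn.

Apply this to the images of the $\alpha_n$ in $M_F$, for $n\in\cN\cap[1,\ell]$. By Proposition \ref{prop:level}, each surgery amounts to cutting along the fiber at height $n\tau/\ell$ and regluing by an arbitrary power of the twist about $\beta_n=g_1\cdots g_n(b)$. Identify that fiber with $S$ by $g_1\cdots g_n$. The curve becomes $b$, and the transition to the fiber at height $(n-1)\tau/\ell$ becomes $g_n$. So the surgery inserts an arbitrary power of $T_b$ after the letter $g_n$ of $F$, as required.
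\end{proof}

\section{Prescribing the monodromy}\label{sec:monodromy}

Call a Penner system \emph{arboreal} if any two of its curves meet at most once and its intersection graph is a tree. Any filling collection of curves with this intersection pattern can be divided in two and oriented so as to be a Penner system with an end curve. Every tree is realized, by plumbing annuli and capping the boundary with discs.

\begin{proposition}\label{prop:coset}
Let $G$ be the group generated by the twists about the curves of a resolvable arboreal system. Suppose that the image of $G$ has finite index in $\Sp(2g,\bZ)$. Then $\cA$ meets $fN_m$ for every $f\in G$ and $m\geq1$.
\end{proposition}

\begin{proof}
Let $b$ be an end curve, meeting $a$. Let $\cS$ be the monoid generated by the $T_{a_i}$, the $T_{b_j}^{-1}$ and $T_b$. Let $\cS_0\subset\cS$ consist of the words in which every curve occurs.

Call a curve $d$ \emph{free} if the image of $\cS$ in $\Mod(S)/N_m$ contains both $T_d$ and $T_d^{-1}$. The curve $b$ is free. Suppose $d$ is free and meets $d'$ once, and choose $\epsilon=\pm1$ with $T_{d'}^\epsilon\in\cS$. By the chain relation \cite{FM}, $(T_dT_{d'})^6$ is the twist about the boundary of a one-holed torus. Hence $(T_d^\epsilon T_{d'}^\epsilon)^{6m}\in N_m$, which expresses $T_{d'}^{-\epsilon}$ modulo $N_m$ as a positive word in $T_d^\epsilon$ and $T_{d'}^\epsilon$. So $d'$ is free. By connectedness all curves are free, and $\cS$ has the same image as $G$. So does $\cS_0$, since it contains a translate of $\cS$.

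By Theorem \ref{thm:twist}, it remains to find a pseudo-Anosov element in $\cS_0\cap fN_m$. There is a matrix in $\Sp(2g,\bZ)$ whose characteristic polynomial is the minimal polynomial of a Salem number of degree $2g$; see \cite{Shin}. Its positive powers have the same property, and one of them is induced by some $v\in\cS_0$. Choose $v'\in\cS_0$ with $vv'\in N_m$. A Salem polynomial is irreducible, is not cyclotomic, and is not a polynomial in $t^k$ for $k>1$. So $v$ and $v'$ are pseudo-Anosov by the Casson--Bleiler criterion \cite[Theorem 14.5]{FM}.

Choose $u\in\cS_0\cap fN_m$, and put $T=(T_aT_b)^{6m}\in\cS\cap N_m$. For $i,j\in\{0,1\}$ and $n\geq1$, we have
\[
f_n=u\,T^i\,v^n\,T^j\,v'^{\,n}\in\cS_0\cap fN_m .
\]
The curve graph is hyperbolic, and the mapping classes acting loxodromically on it are the pseudo-Anosov ones \cite{MM}. Let $v_\pm$ and $v'_\pm$ be the attracting and repelling points of $v$ and $v'$ on its boundary. Being a nontrivial power of a Dehn twist, $T$ fixes none of them. So we can choose $i,j$ with $uT^i(v_+)\neq v'_-$ and $T^j(v'_+)\neq v_-$. By north--south dynamics, $f_n$ is then loxodromic for large $n$.
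\end{proof}

To apply this we need systems for which $G$ is large. By a \emph{form} we mean a quadratic refinement $q$ of the intersection pairing on $H_1(S;\bZ/2)$. Forms correspond to spin structures \cite{Johnson}, and there are two $\Mod(S)$-orbits of them, distinguished by the Arf invariant. The twist about a nonseparating curve $d$ preserves $q$ exactly when $q(d)=1$. We use the following results.
\begin{enumerate}[label=(\alph*)]
\item Every element of $\Sp(2g,\bZ)$ preserves some form \cite[Section 5]{Atiyah}.
\item For a chain of $2g$ curves, the image of $G$ in $\Sp(2g,\bZ)$ contains the level $2$ congruence subgroup \cite{ACampo}.
\item Suppose that the curves of an arboreal system are a basis of $H_1(S;\bZ)$ and that its tree contains the diagram $E_6$. Then the image of $G$ in $\Sp(2g,\bZ)$ is the stabilizer of the form equal to $1$ on this basis (\cite{Janssen}, see \cite[Th\'eor\`eme 3]{Beauville}).
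\item For $g\geq5$, the stabilizer in $\Mod(S)$ of any form is generated by the twists about an arboreal system of pairwise non-isotopic curves (\cite{Hamenstadt}, see also \cite{CS}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:monodromy}]
If a tree with $2g$ vertices has a perfect matching, the intersection form of its plumbing is unimodular. The curves are then a basis of $H_1(S;\bZ)$, and their complement is one disc with $4(2g-1)=8(g-1)+4$ sides. So the system is resolvable.

\smallskip
(1) Apply Proposition \ref{prop:coset} to a chain of $2g$ curves, using (b), with $f=\mathrm{id}$.

\smallskip
(2) The set $\cA$ is invariant under conjugation, and $N_m$ acts trivially on homology. By (a) and Proposition \ref{prop:coset}, it suffices to find, for each Arf invariant, a resolvable arboreal system such that $G$ maps onto the stabilizer of a form with that invariant.

The trees $E_6$ and $E_8$ have perfect matchings, and their forms have Arf invariant $1$ and $0$ respectively. Given a tree with a perfect matching and a leaf $d$, attach a path of two new vertices at the neighbor of $d$, and call the new leaf $d'$. The new tree has a perfect matching. The class $d+d'$ is orthogonal modulo $2$ to the old curves, and $q(d+d')=0$. So the orthogonal complement of the old curves has Arf invariant $0$. This operation raises the genus by one and keeps the Arf invariant. By (c), we are done except for invariant $0$ in genus $3$.

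In that case use a chain of seven curves. Its complement consists of two discs with $12$ sides each. The image of $G$ contains the level $2$ subgroup by (b). Modulo $2$, it is the symmetric group on the eight Weierstrass points, of index $36$ in $\Sp(6,\bZ/2)$. It preserves the form equal to $1$ on the first six curves, since the seventh is the sum of the first, third and fifth. Stabilizers of forms have index $36$ for invariant $0$ and index $28$ for invariant $1$. So the image of $G$ is the full stabilizer of a form of invariant $0$.

\smallskip
(3) By (a), any $f\in\Mod(S)$ preserves a form $q$. We check that the system given by (d) for $q$ is resolvable; Proposition \ref{prop:coset} then applies to $f$.

Give $S$ a translation structure as in Section \ref{sec:fibers}, and let $S^\circ$ be the complement of the vertices. The horizontal vector field on $S^\circ$ is transverse to the curves of the system, so the associated spin structure takes the value $1$ on each of them \cite{Johnson}. These curves generate $H_1(S^\circ;\bZ/2)$, because the intersection graph is a tree. Hence this spin structure is the restriction of $q$, and it extends over each vertex. This means that the index $1-p/2$ of the vector field at each vertex is even, so each disc has $8k+4$ sides.

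A disc with four sides would have two opposite sides on the same curve, as the intersection graph has no cycle. Its other two sides would then be entire curves cobounding an annulus, which is excluded. So $k\geq1$, and the system is resolvable. Finally, every finite index normal subgroup of $\Mod(S)$ contains some $N_m$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}[Short monodromies]
Let $d_1,\dots,d_{2g}$ be a chain of curves on $S$. By Theorem \ref{thm:twist}, the mapping torus of
\[
T_{d_1}T_{d_2}^{-1}T_{d_3}T_{d_4}^{-1}\cdots T_{d_{2g-1}}T_{d_{2g}}^{-1}
\]
carries an Anosov flow, and it is hyperbolic since this map is pseudo-Anosov. In genus $2$ the monodromy is a product of four twists. Examples of this kind were asked for in \cite[Problem 1.2]{BBMY}.
\end{example}

\begin{example}[The rotation matters]
For $n$ prime to $3$, the $n/3$ surgery on the figure-eight knot carries a pseudo-Anosov flow whose only singular orbit is the core of the surgery. This orbit has $6$ prongs and rotation of order $3$. By a theorem of Yu \cite{Yu}, non-integral surgeries on this knot carry no Anosov flow. So the condition on the rotation cannot be dropped from Theorem \ref{thm:main}, even if one asks only for the existence of an Anosov flow on $M$.
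\end{example}

In genus $2$, our argument realizes only the matrices that preserve a form of Arf invariant $1$, because this is the invariant of the stratum $\mathcal H(2)$. This leaves one case of the question of \cite{BBMY}.

\begin{question}
Does $\cA$ map onto $\Sp(4,\bZ)$ when $g=2$?
\end{question}

\begin{thebibliography}{BBMY}

\bibitem[A'C]{ACampo} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979).

\bibitem[AT]{AT} I. Agol and C. C. Tsang, \emph{Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications}, Algebr. Geom. Topol. \textbf{24} (2024).

\bibitem[Ati]{Atiyah} M. F. Atiyah, \emph{Riemann surfaces and spin structures}, Ann. Sci. \'Ecole Norm. Sup. \textbf{4} (1971).

\bibitem[BF]{BF} T. Barbot and S. R. Fenley, \emph{Pseudo-Anosov flows in toroidal manifolds}, Geom. Topol. \textbf{17} (2013).

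\bibitem[BBM]{BBM} T. Barthelm\'e, C. Bonatti and K. Mann, \emph{Nontransitive pseudo-Anosov flows}, arXiv:2411.03586.

\bibitem[BM]{BM} T. Barthelm\'e and K. Mann, \emph{Pseudo-Anosov flows: a plane approach}, arXiv:2509.15375.

\bibitem[Bea]{Beauville} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. \textbf{1194}, Springer, 1986.

\bibitem[BBMY]{BBMY} F. B\'eguin, C. Bonatti, B. Ma and B. Yu, \emph{Construction of Anosov flows on fibered hyperbolic 3-manifolds}, arXiv:2603.06105.

\bibitem[BBY]{BBY} F. B\'eguin, C. Bonatti and B. Yu, \emph{Building Anosov flows on 3-manifolds}, Geom. Topol. \textbf{21} (2017).

\bibitem[BL]{BL} C. Bonatti and R. Langevin, \emph{Un exemple de flot d'Anosov transitif transverse \`a un tore et non conjugu\'e \`a une suspension}, Ergodic Theory Dynam. Systems \textbf{14} (1994).

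\bibitem[CS]{CS} A. Calderon and N. Salter, \emph{Higher spin mapping class groups and strata of abelian differentials over Teichm\"uller space}, Adv. Math. \textbf{389} (2021).

\bibitem[DU]{DU} V. Delecroix and C. Ulcigrai, \emph{Diagonal changes for surfaces in hyperelliptic components}, Geom. Dedicata \textbf{176} (2015).

\bibitem[Doe]{Doering} C. I. Doering, \emph{Persistently transitive vector fields on three-dimensional manifolds}, Pitman Res. Notes Math. Ser. \textbf{160}, 1987.

\bibitem[FM]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Goo]{Goodman} S. Goodman, \emph{Dehn surgery on Anosov flows}, Lecture Notes in Math. \textbf{1007}, Springer, 1983.

\bibitem[Ham]{Hamenstadt} U. Hamenst\"adt, \emph{Generating the spin mapping class group by Dehn twists}, Ann. H. Lebesgue \textbf{4} (2021).

\bibitem[Jan]{Janssen} W. A. M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy groups}, Math. Ann. \textbf{266} (1983).

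\bibitem[Joh]{Johnson} D. Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. \textbf{22} (1980).

\bibitem[Ma\~n]{Mane} R. Ma\~n\'e, \emph{Quasi-Anosov diffeomorphisms and hyperbolic manifolds}, Trans. Amer. Math. Soc. \textbf{229} (1977).

\bibitem[MM]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem[Mos]{Mosher} L. Mosher, \emph{Correction to ``Equivariant spectral decomposition for flows with a $\bZ$-action''}, Ergodic Theory Dynam. Systems \textbf{10} (1990).

\bibitem[Pen]{Penner} R. C. Penner, \emph{A construction of pseudo-Anosov homeomorphisms}, Trans. Amer. Math. Soc. \textbf{310} (1988).

\bibitem[SS]{SS} R. J. Sacker and G. R. Sell, \emph{Existence of dichotomies and invariant splittings for linear differential systems I}, J. Differential Equations \textbf{15} (1974).

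\bibitem[Sha]{Shannon} M. Shannon, \emph{Hyperbolic models of transitive topological Anosov flows in dimension three}, Ann. Sci. \'Ec. Norm. Sup\'er.

\bibitem[Shi]{Shin} H. Shin, \emph{Algebraic degrees of pseudo-Anosov stretch factors}, Algebr. Geom. Topol. \textbf{16} (2016).

\bibitem[Yu]{Yu} B. Yu, \emph{Anosov flows on Dehn surgeries on the figure-eight knot}, Duke Math. J. \textbf{172} (2023).

\end{thebibliography}

\end{document}
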